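\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{variant}[theorem]{Variant}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{locvan}{Local Vanishing Theorem}
\newtheorem*{skoda}{Skoda's Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
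\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\eps}{\epsilon}
\newcommand{\MI}[1]{\mathcal{J}({#1})}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\coker}{coker}

\title{Subadditivity for the Syzygies of Multiplier Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\setcounter{section}{-1}

\section*{Introduction}

In this note we extend the subadditivity theorem of Demailly, Ein and
Lazarsfeld from the generators of a multiplier ideal to its whole free
resolution, and we show that the statement gets stronger with each step of
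the resolution. This leads to new constraints on the syzygies of multiplier
ideals, and in particular determines which complete intersections are
multiplier ideals.

Let $X$ be a smooth complex variety of dimension $n$. Let $D_1$ and $D_2$ be
effective $\QQ$-divisors on $X$, or more generally non-negative rational
combinations of proper closed subschemes. The main theorem of \cite{DEL} is
the inclusion
\begin{equation}\label{S}
\MI{D_1+D_2}\ \subseteq\ \MI{D_1}\cdot\MI{D_2}. \tag{S}
\end{equation}
Pass to the local ring $(R,\frm)$ of a point $x\in X$, and lift the inclusion
of $\MI{D_1+D_2}$ in $\MI{D_1}$ to a map of minimal free resolutions:
\[
\xymatrix{
\cdots\ar[r] & F_2\ar[r]^{d_2}\ar[d]^{\theta_2} & F_1\ar[r]^{d_1}\ar[d]^{\theta_1}
 & F_0\ar[r]\ar[d]^{\theta_0} & \MI{D_1+D_2}\ar[r]\ar[d] & 0\\
\cdots\ar[r] & G_2\ar[r] & G_1\ar[r] & G_0\ar[r] & \MI{D_1}\ar[r] & 0 .
}
\]
Then \eqref{S} says exactly that the matrix $\theta_0$ can be chosen with
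entries in $\MI{D_2}$. Our main result controls all the $\theta_p$ at once.
Write $\MI{D;\fra}\subseteq \MI{D}$ for the multiplier ideal obtained by
adding to $D$ the subscheme defined by an ideal $\fra$.

\begin{thmA}
Let $\fra_p\subseteq\frm$ be the ideal generated by the entries of $d_p$. One
can choose $\theta$ so that, for every $p$ with $F_p\neq0$, the entries of
$\theta_p$ lie in
\[
\MI{D_2;\,\fra_1\fra_2\cdots\fra_p}\ \subseteq\ \MI{D_2;\,\frm^p}.
\]
\end{thmA}

\noi For $p=0$ this is \eqref{S}. The order of vanishing that Theorem A
guarantees is the best possible, for every $D_2$ and at every step of the
resolution.

\begin{thmB}
Fix $D_2$ and $0\le p\le n-1$, and let $k$ be the order of $\MI{D_2;\frm^p}$
at $x$. Then there exists $D_1$ for which no lift $\theta$ has all the
entries of $\theta_p$ in $\frm^{k+1}$.
\end{thmB}

\noi One cannot ask instead for a smallest ideal that serves for all $D_1$,
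because in general there is none (Remark \ref{no.smallest}).

Theorem A holds in several other settings. It is true over any excellent
regular local ring containing $\QQ$ (Theorem \ref{main}), and for the
multiplier ideals of arbitrary plurisubharmonic functions (Theorem
\ref{analytic}). On a normal $\QQ$-Gorenstein variety it holds after
multiplication by the Jacobian ideal (Variant \ref{singular}), and some
correction is needed at every singular point. We also sharpen \eqref{S}
itself: if $I$ is the ideal of a smooth subvariety of codimension $h\ge 1$, then
\[
\MI{D_1+D_2}\ \subseteq\ \sum_{i+j=h-1}\MI{D_1;I^i}\cdot\MI{D_2;I^j}
\]
(Variant \ref{refined}). For large integral multiples of a point this is an
equality, whereas \eqref{S} loses a factor $\frm^{n-1}$.

Work on \eqref{S} since \cite{DEL} has mostly concerned the ambient space.
The inclusion holds on excellent regular schemes of characteristic zero
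\cite{JM}, and it has an analogue for test ideals \cite{HY}. On singular
varieties it fails in general \cite{TW}. Takagi \cite{T1}, \cite{T2} and
Eisenstein \cite{Ei} restored it by multiplying the left-hand side by the
Jacobian ideal or by its integral closure; see also \cite{Sm}. All of these
are statements about $\theta_0$. Variant \ref{singular} contains the formula
of \cite{T1}, although not Eisenstein's refinement of it. The closest earlier
result that we know on the higher $\theta_p$ is due to Lazarsfeld and Lee
\cite{LL}; see also \cite{LLS}, \cite{Lee} and \cite{Kim}. They proved that
\begin{equation}\label{LLmap}
\Tor_p(\frm^{n-p}\JJ,\CC)\lra\Tor_p(\JJ,\CC)
\end{equation}
vanishes for every multiplier ideal $\JJ$. This follows from the case
$D_2=(n-p)\cdot x$ of Theorem A.

Theorem A has content even when $D_2=0$. It then says that the product of the
ideals of entries in the minimal resolution of a multiplier ideal has log
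canonical threshold greater than one. As a consequence, \emph{an ideal
generated by a regular sequence of length $c$ is a multiplier ideal if and
only if its log canonical threshold exceeds $c-1$.} We also obtain the
Artin--Rees number $n-1$ for all syzygy modules of all multiplier ideals, and
an extension to free resolutions of the theorem of Ein, Lazarsfeld and Smith
\cite{ELS} on symbolic powers.

In place of the restriction to the diagonal used in \cite{DEL}, our proof
relies on Grothendieck duality and on twisting the terms of a free complex by
divisors on a log resolution. Both devices have a history. Descriptions of
multiplier ideals through derived direct images appear in \cite{MS} and
\cite{McD}. Twisted Koszul complexes and their relatives are used in
\cite{LT}, \cite{EL}, \cite{LL} and \cite{MMRS}. Here we twist an arbitrary
complex, by an amount read off from its differentials.

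Section 1 recalls what we need about multiplier ideals and proves two lemmas.
Theorems A and B and the variants occupy \S2, and the applications are in
\S3.

\section{Notation and Conventions}

\noi (0.1). Varieties are defined over $\CC$. By a \emph{regular ring} we mean
an excellent regular domain of finite dimension containing $\QQ$. Examples are
the affine and local rings of smooth varieties, and the ring
$\CC\{z_1,\dots,z_n\}$ of convergent power series.

\noi (0.2). A \emph{$\QQ$-subscheme} is a finite formal sum
$D=\sum c_i\,V(\frb_i)$, where the $\frb_i$ are non-zero ideals and the $c_i$
are non-negative rational numbers. An effective $\QQ$-divisor on a smooth
variety is a $\QQ$-subscheme. Powers of an ideal with exponent $\le0$ are the
unit ideal.

\noi (0.3). Complexes $F$, $G$, $P$ of modules are indexed homologically, are
zero in negative degrees, and have finitely generated terms. An
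\emph{augmentation} of $F$ is a map $\alpha:F_0\to M$ with $\alpha d_1=0$. If
$G$ is a resolution of $M$, a \emph{lift} of $\alpha$ is a chain map $F\to G$
whose composition with $G_0\to M$ is $\alpha$.

\section{Multiplier Ideals}

We begin with standard material, for which \cite{PAG}, Chapter 9, is a general
reference. Let $R$ be a regular ring, $X=\Spec R$, and $D$ a $\QQ$-subscheme.
Choose a projective log resolution $\pi:Y\to X$ of $D$; in this generality one
exists by \cite{Tem}. Thus each $\frb_i\OO_Y=\OO_Y(-B_i)$ is invertible, and
$\pi^*D=\sum c_iB_i$ together with the exceptional locus has simple normal
crossing support. The multiplier ideal
\[
\MI{D}=H^0\big(Y,\OO_Y(K_{Y/X}-\lfloor\pi^*D\rfloor)\big)\ \subseteq\ R
\]
does not depend on $\pi$. For a non-zero ideal $\fra$ we put
$\MI{D;\fra}=\MI{D+V(\fra)}$ and $\MI{\fra}=\MI{0;\fra}$. The ideal
$\MI{D;\fra}$ increases with $\fra$, and
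\begin{equation}\label{mult}
\frb\cdot\MI{D;\fra}\ \subseteq\ \MI{D;\fra\frb}.
\end{equation}
If $I$ defines a smooth subvariety of codimension $h$ in a smooth variety,
then $\MI{I^j}=I^{j-h+1}$. On a normal $\QQ$-Gorenstein variety one defines
$\MI{D}$ in the same way, using the divisor
$K_Y-\lfloor\pi^*(K_X+D)\rfloor$.

\begin{locvan}
In the situation above,
\[
H^i\big(Y,\OO_Y(K_{Y/X}-\lfloor\pi^*D\rfloor)\big)=0\quad\text{for } i>0 .
\]
The same holds for $K_Y-\lfloor\pi^*(K_X+D)\rfloor$ when $X$ is an affine
normal $\QQ$-Gorenstein variety.
\end{locvan}

\noi Since $-\pi^*D$ is $\pi$-nef and $\pi$ is birational, this is a case of
the relative Kawamata--Viehweg vanishing theorem. For regular rings in the
sense of (0.1), that theorem is due to Murayama \cite[Theorem A]{Mur}.

\begin{skoda}
Let $\fra$ be a non-zero ideal in the local ring of a point of a smooth or
normal $\QQ$-Gorenstein variety of dimension $n$, and let $j\geq 1$. If $j\ge n$, or
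if $\fra$ is generated by $j$ elements, then
$\MI{\fra^j}=\fra\cdot\MI{\fra^{j-1}}$.
\end{skoda}

\noi See \cite[\S9.6]{PAG} and \cite{LLS}.

The first lemma can be viewed as a derived form of the restriction theorem.
We allow generically finite maps for the sake of Variant \ref{singular}.

\begin{lemma}\label{duality}
Let $A$ be a regular ring, and let $\sigma:Y\to\Spec A$ be a projective,
surjective, generically finite map from a regular integral scheme with
function field $K$. Denote by $K_{Y/A}$ its ramification divisor. Let $B$ be a
divisor on $Y$ such that $\OO_Y(K_{Y/A}-B)$ has no higher cohomology, put
\[
M=H^0\big(Y,\OO_Y(K_{Y/A}-B)\big)\subseteq K,
\]
and let $P$ be a finite projective resolution of the $A$-module $M$. Then
there is a morphism
\[
\rho:\OO_Y(-B)\lra\sigma^*P
\]
in the derived category of $Y$ whose generic stalk $K\to M\otimes_AK$,
followed by the multiplication map $M\otimes_AK\to K$, is the identity.
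\end{lemma}

\begin{proof}
We have $\sigma^!\OO=\OO_Y(K_{Y/A})$, and generically the trace map of
$\sigma$ is the field trace $\Tr:K\to K_0$, where $K_0$ is the fraction field
of $A$. By Grothendieck duality and the hypothesis,
\[
R\Hom_A\big(R\Gamma(Y,\OO_Y(B)),A\big)\ \cong\
R\Gamma\big(Y,\OO_Y(K_{Y/A}-B)\big)\ \cong\ P .
\]
As $A$ is regular, the complex $R\Gamma(Y,\OO_Y(B))$ is perfect, so it is
isomorphic to $P^*=\Hom_A(P,A)$. The counit of adjunction is therefore a
morphism $\sigma^*P^*\to\OO_Y(B)$. Let $\rho$ be its dual.

At the generic point the counit is the multiplication
$K\otimes_{K_0}K\to K$. Hence $\rho$ sends $1$ to $\sum b_i^*\otimes b_i$,
where $(b_i)$ and $(b_i^*)$ are bases of $K$ over $K_0$ that are dual under
the trace form. Finally $\sum b_i^*b_i=1$, because
$\sum\Tr(b_i^*\,y\,b_i)=\Tr(y)$ for all $y\in K$.
\end{proof}

The next definition records how much vanishing accumulates along the
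differentials of a complex.

\begin{definition}
A \textbf{weighted complex} over a domain $R$ is a complex $F$ of free modules
with chosen bases, together with a non-zero ideal $\fra(e)\subseteq R$ for
each basis element $e$, subject to two conditions:
\begin{enumerate}
\item[(i)] $\fra(e)=R$ if $e\in F_0$;
\item[(ii)] if $de=\sum r_{e'}\,e'$, then $r_{e'}\cdot\fra(e')\subseteq\fra(e)$
for every $e'$.
\end{enumerate}
\end{definition}

\noi For instance, if the entries of each $d_p$ lie in a non-zero ideal
$\fra_p$, one can take $\fra(e)=\fra_1\cdots\fra_p$ for $e\in F_p$.

\begin{lemma}\label{twist}
Let $R$ be a Noetherian domain with fraction field $K$, and let
$\pi:Y\to\Spec R$ be a proper birational map with $Y$ regular and integral.
Let $F$ be a bounded weighted complex such that each
$\fra(e)\OO_Y=\OO_Y(-E_e)$ is invertible, and let $P$ be a bounded complex of
projective $R$-modules. Suppose given divisors $B$ and $C$ on $Y$, a morphism
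$\rho:\OO_Y(-B)\to\pi^*P$ in the derived category, and an augmentation
\[
\alpha:F_0\lra H^0\big(Y,\OO_Y(C-B)\big)\subseteq K .
\]
Assume that for every $e$ the sheaf $\OO_Y(C-E_e)$ has no higher cohomology,
and that $\frc(e)=H^0(Y,\OO_Y(C-E_e))$ is contained in $R$. Then there is a
chain map $\theta:F\to P$ such that
\[
\theta(e)\in\frc(e)\cdot P_p\quad\text{for each basis element } e\in F_p,
\]
and such that $\theta\otimes K$ agrees on zeroth homology with the generic
stalk of $\rho\circ\alpha$.
\end{lemma}

\begin{proof}
Inside the constant sheaf $F_p\otimes K$ on $Y$, consider the vector bundle
\[
\FF_p=\bigoplus_e\OO_Y(E_e)\cdot e .
\]
Condition (ii) says that $\dv(r_{e'})+E_{e'}-E_e\ge0$ whenever $r_{e'}\ne0$.
Hence $d$ maps $\FF_p$ to $\FF_{p-1}$, and $\FF$ is a complex. By (i) we have
$\FF_0=\pi^*F_0$, so $\alpha$ defines a map $\FF_0\to\OO_Y(C-B)$. Its
composition with $d_1$ vanishes generically, hence everywhere. Composing with
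$\rho\otimes\OO_Y(C)$, we obtain a morphism
\begin{equation}\label{morphism}
\FF\lra\OO_Y(C-B)\lra\OO_Y(C)\otimes\pi^*P
\end{equation}
in the derived category.

Such morphisms form the zeroth hypercohomology group of the bounded complex
$\FF^*\otimes\OO_Y(C)\otimes\pi^*P$. Each term of this complex is a direct
summand of a sum of sheaves $\OO_Y(C-E_e)$, and so has no higher cohomology.
The hypercohomology is thus computed by the complex of global sections. In
other words, \eqref{morphism} is represented by a chain map. Its component on
the summand $\OO_Y(E_e)\cdot e$ of $\FF_p$ is an element
\[
\theta(e)\in H^0\big(Y,\OO_Y(C-E_e)\otimes\pi^*P_p\big)=\frc(e)\cdot P_p .
\]
The generic stalk of this chain map is therefore a chain map
$F\otimes K\to P\otimes K$ that carries $F$ into $P$, and it has the stated
properties.
\end{proof}

\section{Subadditivity}

We prove Theorem A in a more flexible form, in which $F$ need not be exact and
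each column of $\theta$ is treated separately.

\begin{theorem}\label{main}
Let $R$ be a regular ring, let $D_1$ and $D_2$ be $\QQ$-subschemes of
$\Spec R$, and let $G$ be a free resolution of $\MI{D_1}$. Let $F$ be a
weighted complex with an augmentation
\[
\alpha:F_0\lra\MI{D_1+D_2}\subseteq\MI{D_1}.
\]
Then $\alpha$ has a lift $\theta:F\to G$ such that
\[
\theta(e)\ \in\ \MI{D_2;\fra(e)}\cdot G_p
\]
for every $p$ and every basis element $e\in F_p$.
\end{theorem}

\begin{proof}
Let $P$ be a finite projective resolution of $\MI{D_1}$, of length $\ell$. It
suffices to construct $\theta$ with $P$ in place of $G$, since we can then
compose with a comparison map $P\to G$. A chain map to $P$ that is defined on
$F$ in degrees $\le\ell+1$ extends by zero, so we may assume that $F$ is
bounded.

Take a common log resolution $\pi:Y\to X=\Spec R$ of $D_1$, $D_2$ and the
finitely many ideals $\fra(e)$, and put
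\[
B=\lfloor\pi^*D_1\rfloor,\qquad C=K_{Y/X}-\lfloor\pi^*D_2\rfloor .
\]
By local vanishing, Lemma \ref{duality} applies with $A=R$ and $M=\MI{D_1}$.
It gives a morphism $\rho:\OO_Y(-B)\to\pi^*P$ that is generically the
identity. Since
$\lfloor\pi^*(D_1+D_2)\rfloor\ge\lfloor\pi^*D_1\rfloor+\lfloor\pi^*D_2\rfloor$,
we have
\[
\MI{D_1+D_2}\ \subseteq\ H^0\big(Y,\OO_Y(C-B)\big).
\]
Moreover $C-E_e=K_{Y/X}-\lfloor\pi^*(D_2+V(\fra(e)))\rfloor$. Hence
$\OO_Y(C-E_e)$ has no higher cohomology, and its module of sections is
$\MI{D_2;\fra(e)}$. Lemma \ref{twist} now provides a chain map $\theta:F\to P$
with the required entries. The induced map $F_0\to\MI{D_1}$ agrees with
$\alpha$ generically, so it equals $\alpha$.
\end{proof}

Theorem A is the case in which $F$ is the minimal resolution of
$\MI{D_1+D_2}$ and $\fra(e)=\fra_1\cdots\fra_p$ for $e\in F_p$. We turn to its
sharpness.

\begin{proof}[Proof of Theorem B]
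Let $z_0,\dots,z_p$ be general linear combinations of generators of $\frm$.
Extend them to a system of local coordinates $z_0,\dots,z_{n-1}$, and put
$I=(z_0,\dots,z_p)$. By Bertini's theorem, applied on a log resolution of
$D_2$ and $\frm$,
\[
\MI{D_2;\frm^p}\ =\ \JJ\big(D_2+\tfrac{p}{p+1}\dv(z_0\cdots z_p)\big).
\]
As $z_0\cdots z_p\in I^{p+1}$, the right-hand side lies in $\MI{D_2;I^p}$. So
there exists $g\in\MI{D_2;I^p}$ of order exactly $k$.

Take $D_1=(p+k+1)\cdot V(I)$. Then $\MI{D_1}=I^{k+1}$, whose minimal
resolution $G$ has length $p$, and
$g\cdot I^{k+1}\subseteq\MI{D_1+D_2}$ by \eqref{mult}. Let $\beta:G\to F$ lift
multiplication by $g$. Suppose that $\theta$ is a lift of the inclusion with
$\theta_p(F_p)\subseteq\frm^{k+1}G_p$. The composition $\theta\beta$ is
homotopic to $g\cdot\mathrm{id}_G$. If $p=0$ this gives $g\in\frm^{k+1}$,
which is false. If $p\ge1$, denote by $\partial:G_p\to G_{p-1}$ the last
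differential of $G$. Since $G_{p+1}=0$, we get
\[
g\cdot\mathrm{id}_{G_p}=\theta_p\beta_p+s\,\partial
\]
for some $s:G_{p-1}\to G_p$. It follows that $g$ annihilates
$\coker(\partial^*)\otimes R/\frm^{k+1}$.

To see that this is impossible, let $S=\CC[z_0,\dots,z_{n-1}]$, and regard $I$
as an ideal of $S$. The complex $G$ is obtained from the graded resolution of
$I^{k+1}$ over $S$, which is linear. Thus $\coker(\partial^*)=W\otimes_SR$,
where $W=\Ext^{p+1}_S(S/I^{k+1},S)$ is generated in a single degree. Being the
canonical module of the Cohen--Macaulay ring $S/I^{k+1}$, the module $W$ has
annihilator $I^{k+1}$. Under the identification $R/\frm^{k+1}=S/S_{>k}$, the
element $g$ becomes a non-zero form $g_k$ of degree $k$. This form is not in
$I^{k+1}$, so $g_kw\ne0$ for some homogeneous minimal generator $w$ of $W$. For
reasons of degree $g_kw\notin S_{>k}W$, a contradiction.
\end{proof}

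The case $k=0$ of Theorem B, together with Theorem A, yields an exact
criterion.

\begin{corollary}\label{tor}
Fix $D_2$ and $0\le p\le n-1$. The natural map
\[
\Tor_p\big(\MI{D_1+D_2},\CC\big)\lra\Tor_p\big(\MI{D_1},\CC\big)
\]
vanishes for all $D_1$ if and only if $\MI{D_2;\frm^p}\neq R$. \qed
\end{corollary}

\noi For $D_2=(n-p)\cdot V(\frm)$ we have $\MI{D_2;\frm^p}=\frm$, and
$\frm^{n-p}\MI{D_1}\subseteq\MI{D_1+D_2}$ by \eqref{mult}. So the Corollary
contains the vanishing of \eqref{LLmap}.

\begin{remark}\label{no.smallest}
Call an ideal $\frc$ \emph{admissible} for $(D_2,p)$ if for every $D_1$ some
lift $\theta$ has the entries of $\theta_p$ in $\frc$. Theorems A and B say
that $\MI{D_2;\frm^p}$ is an admissible ideal of the largest possible order.
There need not be a smallest admissible ideal. Take $n=2$, $p=1$ and
$D_2=2\cdot V(\frm)$, so that $k=2$. We claim that every reduction $\frq$ of
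$\frm^2$ is admissible. Write $M=\MI{D_1}$ and
$J=\MI{D_1+D_2}=\MI{D_1;\frq}$. One sees on a log resolution that
$(J:\frq)\subseteq M$. By local duality, the image of $\Ext^1(M,R)$ in
$\Ext^1(J,R)=\coker(d_1^*)$ then lies in $\frq\cdot\Ext^1(J,R)$. So we can move
the entries of $\theta_1$ into $\frq$ by a homotopy. But in local coordinates
$u,v$, the intersection of the three reductions $(u^2,v^2)$ and
$(uv,u^2\pm v^2)$ lies in $\frm^3$. By Theorem B it contains no admissible
ideal.
\end{remark}

The first variant improves the statement for $p=0$. It comes from applying
\eqref{S} on the deformation to the normal cone.

\begin{variant}\label{refined}
Let $X$ be a smooth variety, and let $I$ be the ideal of a smooth subvariety
of codimension $h\ge1$. Then
\[
\MI{D_1+D_2}\ \subseteq\ \sum_{i=0}^{h-1}\MI{D_1;I^i}\cdot\MI{D_2;I^{h-1-i}} .
\]
\end{variant}

\begin{proof}
We may assume that $X=\Spec R$. Let $\XX=\Spec R[t,It^{-1}]$. This is an open
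subset of the blow-up of $X\times\AAA^1$ along $V(I,t)$, so it is smooth, and
$K_{\XX/X\times\AAA^1}=h\cdot\dv(t)$. We claim that for any $\QQ$-subscheme $D$
of $X$, the multiplier ideal of its inverse image on $\XX$ is
\begin{equation}\label{rees}
\MI{\XX,D}=\bigoplus_{k\in\ZZ}\MI{D;I^{k+h-1}}\,t^{-k}.
\end{equation}
Granting this, apply \eqref{S} on $\XX$ and compare the coefficients of
$t^{h-1}$. We get the asserted inclusion, but with $i$ running over $\ZZ$. The
terms with $i<0$ are contained in the term $i=0$, and those with $i>h-1$ in the
term $i=h-1$, so the Variant follows.

The left-hand side of \eqref{rees} is invariant under rescaling $t$, so it is
homogeneous. Fix $0\ne f\in R$ and $k\in\ZZ$, and put $j=k+h-1$. Let
$\pi:Y\to X$ be a log resolution of $D$, $I$ and $f$, and let $E_\nu$ be the
components of the resulting simple normal crossing divisor. Put
\[
c_\nu=\ord_{E_\nu}\big(\dv f+K_{Y/X}-\pi^*D\big)+1,\qquad e_\nu=\ord_{E_\nu}(I).
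\]
Then $f\in\MI{D;I^j}$ if and only if
\begin{equation}\label{cond1}
c_\nu>\max(j,0)\,e_\nu\quad\text{for all }\nu .
\end{equation}
On the other hand, $ft^{-k}\in\MI{\XX,D}$ if and only if
$w(ft^{-k})+A_\XX(w)-w(D)>0$ for every divisorial valuation $w$ with a center
on $\XX$, where $A_\XX$ is the log discrepancy. These $w$ are the divisorial
valuations centered on $X\times\AAA^1$ for which
$\sum e_\nu w(E_\nu)\ge w(t)$. Let $a(w)\ge0$ be the log discrepancy of $w$
with respect to the simple normal crossing pair
$(Y\times\AAA^1,\sum E_\nu+\dv(t))$. Then the condition becomes
\begin{equation}\label{cond2}
a(w)+\sum c_\nu w(E_\nu)-j\,w(t)>0 .
\end{equation}
Assume \eqref{cond1}. Then \eqref{cond2} is clear if some $w(E_\nu)>0$.
Otherwise $w(t)=0$, and $a(w)$ is the log discrepancy of $w$ over
$Y\times\AAA^1$, which is positive. Conversely, \eqref{cond1} follows from
\eqref{cond2} applied to the monomial valuations with $w(E_\nu)=1$ and with
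$w(t)=0$ or $w(t)=e_\nu$, for which $a(w)=0$.
\end{proof}

\noi For example, let $I=\frm$ and $D_i=c_i\cdot V(\frm)$ with integers
$c_i\ge n-1$. Then both sides equal $\frm^{c_1+c_2-n+1}$, while
$\MI{D_1}\cdot\MI{D_2}=\frm^{c_1+c_2-2n+2}$.

Next we allow the ambient variety to be singular. The resolutions may now be
infinite.

\begin{variant}\label{singular}
Let $X$ be a normal $\QQ$-Gorenstein variety of dimension $n$ with Jacobian
ideal $\Jac_X=\Fitt_n\Omega_X$, and let $R=\OO_{X,x}$. Let $D_1$, $D_2$, $F$,
$G$ and $\alpha$ be as in Theorem \ref{main}, over this ring $R$. Then for
every $g\in\Jac_X\cdot R$ the map $g\alpha$ has a lift $\theta:F\to G$ with
\[
\theta(e)\in\MI{D_2;\fra(e)}\cdot G_p\quad\text{for each basis element } e\in F_p .
\]
\end{variant}

\begin{proof}
The elements $g$ for which the conclusion holds form an ideal. We may assume
that $X\subseteq\AAA^N$ is affine, and that the $D_i$ and the $\fra(e)$ come
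from $X$. A general linear projection $u:X\to\AAA^n=\Spec A$ is finite, and the
ideals $\Fitt_0\Omega_{X/\AAA^n}$ for general $u$ generate $\Jac_X$. Indeed,
they are generated by minors of the Jacobian matrix of $X$ that depend linearly
on the Pl\"ucker coordinates of $\ker u$. So we may fix $u$ and assume that
$0\ne g\in\Fitt_0\Omega_{X/\AAA^n}$. The ramification divisor $Q$ of $u$ is a
canonical divisor of $X$, hence $\QQ$-Cartier, and $\dv(g)\ge Q$.

Let $P'$ be a finite projective resolution of $\MI{X,D_1}$ as an $A$-module,
and let $P=P'\otimes_AR$. The multiplication map
$\MI{X,D_1}\otimes_AR\to\MI{D_1}$ lifts to a chain map $\gamma:P\to G$. As
before we may assume that $F$ is bounded. Let $\pi:Y\to X$ be a common log
resolution of $Q$, $D_1$, $D_2$ and the $\fra(e)$. With $K_X=Q$ we have
$K_Y=K_{Y/A}$. Put
\[
B=\lfloor\pi^*(Q+D_1)\rfloor,\qquad C=K_Y-\lfloor\pi^*(Q+D_2)\rfloor .
\]
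Lemma \ref{duality} applies to $\sigma=u\circ\pi$ and $M=\MI{X,D_1}$. After
localizing at $x$, it gives $\rho:\OO_Y(-B)\to\pi^*P$. Since $\dv(g)\ge Q$,
\[
g\cdot\MI{D_1+D_2}\subseteq
H^0\big(\OO_Y(K_Y-\lfloor\pi^*(2Q+D_1+D_2)\rfloor)\big)
\subseteq H^0\big(\OO_Y(C-B)\big).
\]
The sheaves $\OO_Y(C-E_e)$ have no higher cohomology, and their modules of
sections are the ideals $\MI{D_2;\fra(e)}$. Apply Lemma \ref{twist} to
$g\alpha$, and compose the resulting map $F\to P$ with $\gamma$. By the last
assertion of Lemma \ref{duality}, the composition is a lift of $g\alpha$.
\end{proof}

\noi For $p=0$ this is Takagi's formula
$\Jac_X\cdot\MI{D_1+D_2}\subseteq\MI{D_1}\cdot\MI{D_2}$.

\begin{remark}
One can take $g=1$ in Variant \ref{singular} only if $x$ is a smooth point.
Indeed, let $D_1=n\cdot V(\frm)$ and $D_2=0$, let $F=G$ be the minimal
resolution of $\MI{\frm^n}$, and put $\fra(e)=\frm^p$ for $e\in F_p$. A lift of
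the identity is an automorphism of $G$. If the entries of $\theta_n$ lie in
$\MI{\frm^n}\subseteq\frm$, then $G_n=0$. So
$\MI{\frm^n}=\frm\cdot\MI{\frm^{n-1}}$ has finite projective dimension, and $R$
is regular by a theorem of Levin and Vasconcelos \cite{LV}. A similar use of
multiplier ideals to detect regularity is made in \cite{MS}.
\end{remark}

\begin{remark}
Unlike \eqref{S}, Theorem A has no analogue for test ideals. Every non-zero
ideal of $\mathbb{F}_q[[u,v]]$ is a test ideal \cite{MY}, and in particular
$\fra=(u^2,v^2)$ is one. For its Koszul resolution we have $\fra_1=\fra$. The
analogue of Theorem A with $D_2=0$ would force $\tau(\fra)$ to be the unit
ideal, but $\fra$ has $F$-pure threshold $1$.
\end{remark}

We end the section with the analytic case. Let $R=\CC\{z_1,\dots,z_n\}$. For a
plurisubharmonic germ $\phi\not\equiv-\infty$, the ideal $\MI{\phi}\subseteq R$
consists of those $f$ for which $|f|^2e^{-2\phi}$ is integrable near $0$. If
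$\frb=(f_1,\dots,f_r)$, we write $|\frb|^2=\sum|f_i|^2$. For
$D=\sum c_iV(\frb_i)$ one has $\MI{D}=\MI{\sum c_i\log|\frb_i|}$.

\begin{theorem}\label{analytic}
Let $\phi$ and $\psi$ be plurisubharmonic germs at $0\in\CC^n$, and let $G$ be
a free resolution of $\MI{\phi}$. Let $F$ be a weighted complex with an
augmentation $\alpha:F_0\to\MI{\phi+\psi}\subseteq\MI{\phi}$. Then $\alpha$ has
a lift $\theta:F\to G$ with
\[
\theta(e)\in\JJ\big(\psi+\log|\fra(e)|\big)\cdot G_p
\quad\text{for each basis element } e\in F_p .
\]
\end{theorem}

\begin{proof}
We may assume as before that $G$ and $F$ are bounded. By the strong openness
theorem of Guan and Zhou \cite{GZ}, there is a rational $\eps>0$ such that
$\MI{\phi+\psi}=\MI{(1+\eps)(\phi+\psi)}$. Put
\[
\phi_m=\tfrac1m\log|\MI{m\phi}|,\qquad \psi_m=\tfrac1m\log|\MI{m\psi}| .
\]
By Demailly's approximation theorem \cite{De}, we have $\phi\le\phi_m+O(1)$ and
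$\psi\le\psi_m+O(1)$ near $0$. Hence $\MI{\phi+\psi}\subseteq\MI{D_1+D_2}$,
where
\[
D_1=\tfrac{1+\eps}{m}\,V\big(\MI{m\phi}\big),\qquad
D_2=\tfrac{1+\eps}{m}\,V\big(\MI{m\psi}\big).
\]
We claim that for a fixed non-zero ideal $\fra$ and all $m\gg0$,
\begin{equation}\label{approx}
\MI{D_2;\fra}\ \subseteq\ \MI{\psi+\log|\fra|}.
\end{equation}
The same statement for $\phi$ and $\fra=R$ gives $\MI{D_1}\subseteq\MI{\phi}$.
Since there are only finitely many $\fra(e)$, it then suffices to apply Theorem
\ref{main} to $D_1$ and $D_2$, and to compose with a lift of
$\MI{D_1}\subseteq\MI{\phi}$.

To prove \eqref{approx} we follow an argument from \cite{DPS}. A computation on
a log resolution of $\fra$ gives $q>1$ such that $|f|^2|\fra|^{-2}$ is in $L^q$
near $0$ for all $f\in\MI{\fra}$. Let $f\in\MI{D_2;\fra}\subseteq\MI{\fra}$. On
the set where $\psi\ge(1+\eps)\psi_m$, the function
$|f|^2|\fra|^{-2}e^{-2\psi}$ is integrable near $0$ by the choice of $f$. On
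the complementary set $U$ we have $\psi_m-\psi\ge-\frac{\eps}{1+\eps}\psi$. But
$e^{2m(\psi_m-\psi)}$ is integrable near $0$, by the definition of $\psi_m$.
Therefore $e^{-2\psi}$ is in $L^{m\eps/(1+\eps)}$ on the part of $U$ near $0$.
As soon as $m\eps/(1+\eps)\ge q/(q-1)$, H\"older's inequality shows that
$|f|^2|\fra|^{-2}e^{-2\psi}$ is integrable there as well.
\end{proof}

\section{Syzygies of Multiplier Ideals}

In this section $(R,\frm)$ is the local ring of a point on a smooth variety of
dimension $n$. Let $\JJ=\MI{D}\subseteq R$ be a multiplier ideal, let $G$ be
its minimal free resolution, and let $\fra_p$ be the ideal of entries of
$d_p:G_p\to G_{p-1}$. Write $Z_p=d_{p+1}(G_{p+1})\subseteq G_p$ for the module
of $(p+1)$-st syzygies.

Artin--Rees numbers that are uniform along the resolution of a fixed module
were studied in \cite{EH} and \cite{AHS}. For multiplier ideals we get an
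explicit number that does not depend on the module.

\begin{theorem}\label{AR}
Let $\frb\subseteq R$ be a non-zero ideal, and let $p\ge0$ be such that
$G_p\ne0$. Then
\[
Z_p\cap\frb\,G_p\ \subseteq\ \MI{\fra_1\cdots\fra_p\,\frb}\cdot Z_p .
\]
In particular $Z_p\cap\frb^{k+n-1}G_p\subseteq\frb^kZ_p$ for all $k\ge1$.
\end{theorem}

\begin{proof}
Let $\zeta\in Z_p\cap\frb\,G_p$. Form a complex $F$ by adjoining to $G$ one
basis element $e$ in degree $p+1$, with $de=\zeta$. Give the basis elements of
$G_q$ the weight $\fra_1\cdots\fra_q$, and give $e$ the weight
$\fra_1\cdots\fra_p\,\frb$. Apply Theorem \ref{main} with $D_1=D$ and $D_2=0$.
The resulting map $\theta:F\to G$ satisfies
\[
\theta(\zeta)=d\,\theta(e)\ \in\ \MI{\fra_1\cdots\fra_p\,\frb}\cdot Z_p .
\]
The restriction of $\theta$ to $G$ lifts the identity of $\JJ$, so it is an
automorphism of the minimal complex $G$. Applying its inverse gives the first
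assertion. The second follows because $\MI{\frb^{k+n-1}}\subseteq\frb^k$ by
Skoda's theorem.
\end{proof}

For $p\ge1$, a \emph{minimal $p$-th syzygy} of $\JJ$ is an element of $Z_{p-1}$
that is not in $\frm Z_{p-1}$. Recall that $\MI{\fra^c}=R$ if and only if the
log canonical threshold $\lct(\fra)$ exceeds $c$.

\begin{corollary}\label{klt}
Let $\frb$ be the ideal generated by the coordinates of a minimal $p$-th syzygy
of $\JJ$. Then
\[
\lct(\fra_1\cdots\fra_{p-1}\,\frb)>1 .
\]
In particular $\lct(\fra_1\cdots\fra_\ell)>1$, where $\ell$ is the projective
dimension of $\JJ$.
\end{corollary}

\begin{proof}
By Theorem \ref{AR} the syzygy lies in
$\MI{\fra_1\cdots\fra_{p-1}\,\frb}\cdot Z_{p-1}$, so this multiplier ideal is
not contained in $\frm$. For the last statement take $p=\ell$, and note that
$\frb\subseteq\fra_\ell$.
\end{proof}

\noi Lazarsfeld and Lee \cite{LL} proved that $\frb\not\subseteq\frm^{n+1-p}$.
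This follows from the Corollary, since $\fra_i\subseteq\frm$ and
$\lct(\frm^n)=1$. For complete intersections our condition is also sufficient.

\begin{corollary}\label{ci}
Let $I\subseteq\frm$ be generated by a regular sequence of length $c\ge1$. Then
$I$ is a multiplier ideal if and only if $\lct(I)>c-1$. In that case
$I=\MI{I^c}$.
\end{corollary}

\begin{proof}
The minimal resolution of $I$ is the truncated Koszul complex. It has length
$c-1$, and $\fra_1=\dots=\fra_{c-1}=I$. So if $I$ is a multiplier ideal, then
$\MI{I^{c-1}}=R$ by Corollary \ref{klt}. Conversely, if $\MI{I^{c-1}}=R$, then
$\MI{I^c}=I$ by Skoda's theorem.
\end{proof}

\noi For example, consider $I=(u^2-v^4,\ w^4-v^4)$ at the origin of $\CC^3$. It
is radical, hence integrally closed. Its one minimal syzygy has order $2=n-1$,
as \cite{LL} allows. But $\lct(I)\le\lct(u^2,v^4,w^4)=1$, so $I$ is not a
multiplier ideal.

Finally, Ein, Lazarsfeld and Smith \cite{ELS} deduced from \eqref{S} that
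$\frq^{(hm)}\subseteq\frq^m$ for a radical ideal $\frq$ whose minimal primes
have height at most $h$. Their argument, with Theorem \ref{main} in place of
\eqref{S}, extends this to all syzygies.

\begin{corollary}
Let $\frq\subseteq R$ be a non-zero radical ideal whose minimal primes have
height at most $h$, and let $k,\ell\ge1$. The inclusion
$\frq^{(h(k+\ell))}\subseteq\frq^k$ lifts to a map of minimal free resolutions
all of whose entries lie in $\frq^\ell$. Hence
\[
\Tor_p\big(\frq^{(h(k+\ell))},N\big)\lra\Tor_p\big(\frq^k,N\big)
\]
vanishes for all $p\ge0$ and every $R$-module $N$ annihilated by $\frq^\ell$.
\end{corollary}

\begin{proof}
Put $m=k+\ell$ and $D=\frac1m V(\frq^{(hm)})$. At each minimal prime $\frp$ of
$\frq$ we have $\MI{D}R_\frp=\MI{\frp^h}R_\frp\subseteq\frp R_\frp$. Thus
$\MI{D}\subseteq\frq$, and $\MI{jD}\subseteq\frq^j$ for all $j\ge1$ by
\eqref{S}. Moreover $\frq^{(hm)}\subseteq\MI{kD+\ell D}$ by \eqref{mult}. Apply
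Theorem \ref{main} with $D_1=kD$ and $D_2=\ell D$ to the minimal resolution of
$\frq^{(hm)}$, with all weights equal to $R$, and compose with a lift of
$\MI{kD}\subseteq\frq^k$.
\end{proof}

\begin{thebibliography}{MMRS}

\bibitem[AHS]{AHS} I. Aberbach, A. Hosry and J. Striuli, \emph{Uniform
Artin--Rees bounds for syzygies}, Adv. Math. 285 (2015), 478--496.

\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[DEL]{DEL} J.-P. Demailly, L. Ein and R. Lazarsfeld, \emph{A
subadditivity property of multiplier ideals}, Michigan Math. J. 48 (2000),
137--156.

\bibitem[DPS]{DPS} J.-P. Demailly, T. Peternell and M. Schneider,
\emph{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat.
J. Math. 12 (2001), 689--741.

\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{A geometric effective
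Nullstellensatz}, Invent. Math. 137 (1999), 427--448.

\bibitem[ELS]{ELS} L. Ein, R. Lazarsfeld and K. Smith, \emph{Uniform bounds and
symbolic powers on smooth varieties}, Invent. Math. 144 (2001), 241--252.

\bibitem[EH]{EH} D. Eisenbud and C. Huneke, \emph{A finiteness property of
infinite resolutions}, J. Pure Appl. Algebra 201 (2005), 284--294.

\bibitem[Ei]{Ei} E. Eisenstein, \emph{Generalizations of the restriction
theorem for multiplier ideals}, arXiv:1001.2841.

\bibitem[GZ]{GZ} Q. Guan and X. Zhou, \emph{A proof of Demailly's strong
openness conjecture}, Ann. of Math. 182 (2015), 605--616.

\bibitem[HY]{HY} N. Hara and K. Yoshida, \emph{A generalization of tight
closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003), 3143--3174.

\bibitem[JM]{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and
asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012),
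2145--2209.

\bibitem[Kim]{Kim} D. Kim, \emph{The exactness of a general Skoda complex},
arXiv:1007.0551.

\bibitem[Laz]{PAG} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II},
Springer, 2004.

\bibitem[LL]{LL} R. Lazarsfeld and K. Lee, \emph{Local syzygies of multiplier
ideals}, Invent. Math. 167 (2007), 409--418.

\bibitem[LLS]{LLS} R. Lazarsfeld, K. Lee and K. Smith, \emph{Syzygies of
multiplier ideals on singular varieties}, Michigan Math. J. 57 (2008),
511--521.

\bibitem[Lee]{Lee} S. Lee, \emph{Filtrations and local syzygies of multiplier
ideals}, J. Algebra 315 (2007), 629--639.

\bibitem[LV]{LV} G. Levin and W. Vasconcelos, \emph{Homological dimensions and
Macaulay rings}, Pacific J. Math. 25 (1968), 315--323.

\bibitem[LT]{LT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings
and a theorem of Brian\c{c}on--Skoda about integral closures of ideals},
Michigan Math. J. 28 (1981), 97--116.

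\bibitem[MMRS]{MMRS} L. Ma, P. McDonald, R. R.G. and K. Schwede, \emph{The
Brian\c{c}on--Skoda theorem for pseudo-rational and Du Bois singularities and
uniformity in excellent rings}, arXiv:2510.11540.

\bibitem[MS]{MS} L. Ma and K. Schwede, \emph{A Kunz-type characterization of
regular rings via alterations}, J. Pure Appl. Algebra 224 (2020), 1124--1131.

\bibitem[McD]{McD} P. McDonald, \emph{Multiplier ideals and klt singularities
via (derived) splittings}, preprint, 2023.

\bibitem[Mur]{Mur} T. Murayama, \emph{Relative vanishing theorems for
$\mathbf{Q}$-schemes}, Algebr. Geom. 12 (2025); arXiv:2101.10397.

\bibitem[MY]{MY} M. Musta\c{t}\u{a} and K. Yoshida, \emph{Test ideals vs.\
multiplier ideals}, Nagoya Math. J. 193 (2009), 111--128.

\bibitem[Sm]{Sm} D. Smolkin, \emph{A new subadditivity formula for test
ideals}, arXiv:1805.08739.

\bibitem[T1]{T1} S. Takagi, \emph{Formulas for multiplier ideals on singular
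varieties}, Amer. J. Math. 128 (2006), 1345--1362.

\bibitem[T2]{T2} S. Takagi, \emph{A subadditivity formula for multiplier ideals
associated to log pairs}, Proc. Amer. Math. Soc. 141 (2013), 93--102.

\bibitem[TW]{TW} S. Takagi and K. Watanabe, \emph{When does the subadditivity
theorem for multiplier ideals hold?}, Trans. Amer. Math. Soc. 356 (2004),
3951--3961.

\bibitem[Tem]{Tem} M. Temkin, \emph{Desingularization of quasi-excellent
schemes in characteristic zero}, Adv. Math. 219 (2008), 488--522.

\end{thebibliography}

\end{document}
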